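\documentclass[11pt,fleqn,titlepage]{report}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\providecommand{\CC}{{\mathbb{C}}}
\providecommand{\RR}{{\mathbb{R}}}
\providecommand{\VV}{{\mathcal V}}
\providecommand{\LL}{{\mathcal L}}
\providecommand{\db}{{\bar\partial}}
\providecommand{\Hess}{{\rm Hess}}
\providecommand{\ep}{{\varepsilon}}
\providecommand{\QED}{{\hfill{} $\Box$}}
\newcommand{\ang}[1]{\langle #1 \rangle}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\begin{document}

\title{The Rockland Condition and the Local Embedding of CR Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\Large \bf Abstract}\end{center}
\vskip 12pt

\noindent
On a closed contact manifold, the Rockland condition on model operators leads to Fredholm operators and to index theory. We show that, for the Kohn Laplacian on $(0,1)$-forms, the same condition decides a local question: whether an abstract CR structure is necessarily induced by an embedding in complex space.

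In particular, every smooth strictly pseudoconvex CR manifold of dimension five is locally embeddable. This is the case left open by the theorems of Kuranishi and Akahori. We also prove local embeddability for pseudoconvex CR manifolds of Levi rank at least two, and for $2$-pseudoconcave CR manifolds of any codimension.

The proof needs no homotopy formula. It combines a Carleman estimate with an iteration in which the Carleman parameter tends to infinity.

\tableofcontents

\chapter{Introduction}

This paper solves the local embedding problem for CR structures on contact manifolds. The most important new case is the following.
\begin{quote}
{\em Every smooth strictly pseudoconvex CR manifold of dimension five is locally CR diffeomorphic to a real hypersurface in $\CC^3$.}
\end{quote}

The problem goes back to the origins of the Heisenberg calculus, which grew out of the work of Folland and Stein on the tangential Cauchy--Riemann equations [FS]. The principle of that calculus is that an operator is governed by its model operators on the osculating groups. When these satisfy the Rockland condition one obtains Fredholm operators on closed manifolds, and van Erp proved that their index is given by the Atiyah--Singer formula [Er]. This global theory has since been made explicit [BE], [GE], and extended far beyond contact manifolds [GK], [Mo].

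Its motivating examples, the Szeg\"o projector and the Toeplitz operators, live on the boundary of a complex domain. It is natural to ask whether the model operators also decide that an abstract CR manifold {\em is} such a boundary. For {\em closed} strictly pseudoconvex manifolds of dimension at least five, Boutet de Monvel obtained an embedding from the subellipticity of the Kohn Laplacian $\Box_b$ [Bo]. But that argument is global, and does not apply to a germ.

The local problem has a long history. Nirenberg found a strictly pseudoconvex counterexample in dimension three [Ni], and Jacobowitz and Tr\`eves found counterexamples whenever the Levi form has signature $(1,q)$ [JT]. Kuranishi proved that strictly pseudoconvex structures are locally embeddable in dimension at least nine [Ku], and Akahori reached dimension seven [Ak]. Webster gave a proof based on Henkin's homotopy formula [We1], [GW]. Catlin showed that $M$ locally bounds a complex manifold on a given side if its Levi form has {\em three} positive eigenvalues, and derived embedding theorems from this [Ca2].

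To our knowledge, the remaining nondegenerate cases have been open. They are the definite signature in dimension five, and the signatures $(2,q)$ with $q\ge 2$. There is a real obstacle: Nagel and Rosay proved that the local homotopy formula needed for Webster's method does not exist in dimension five [NR]. For $2$-pseudoconcave manifolds the closest result we know is Laurent-Thi\'ebaut's theorem on small perturbations of compact embedded manifolds [La].

We prove that a smooth CR manifold is locally embeddable at a point $m$ in each of the following cases (Theorem \ref{MAIN}):
\begin{quote}
(a) {\em the codimension is arbitrary, and the Levi form at $m$ in every nonzero characteristic codirection has at least two positive eigenvalues;}

(b) {\em the codimension is one, the manifold is pseudoconvex near $m$, and the Levi form at $m$ has rank at least two.}
\end{quote}
Together with the known counterexamples this completes the picture on contact manifolds. All CR structures of a given signature are locally embeddable if and only if the model operator of $\Box_b$ on $(0,1)$-forms is a Rockland operator. We also solve the integrability problem for CR vector bundles in dimension five; higher dimensions were treated by Webster [We2].

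\vskip 6pt
We follow Catlin in deforming an almost complex structure on a thin lens attached to $M$, equipped with a complete metric. The obstruction to integrability is a form of degree two. With only two positive eigenvalues, there is no estimate for such forms up to the free boundary of the lens, and we do not try to prove one. We use only a Carleman estimate for compactly supported forms, of the kind found in [AV] and [H\"o].

With weight $e^{\tau\psi}$, this estimate solves the linearized equation up to an error that is {\em not} small. However, by Agmon's method [Ag], the error decays away from the free boundary at an additional rate of order $\sqrt{\tau}$. So the next step can be taken with a larger value of $\tau$. This observation is the new idea of the paper. We can take $\tau=k^{3/2}$ at step $k$. Shrinking the lens by $k^{-5/4}$ then gains a factor $\exp(-k^{1/4})$, which beats all polynomial losses, while the total shrinkage stays finite. High derivatives are recovered by interpolation, as is customary in rapidly convergent iterations (compare [GW]).

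Chapter \ref{chapter:geometry} sets up the geometry and proves the Carleman estimate. Chapter \ref{chapter:embedding} contains the iteration. The correction step is stated in section \ref{section:step} and proved in section \ref{section:technical}. The improvement of Catlin's extension theorem from three eigenvalues to two is Theorem \ref{thm:extension}, and the embedding theorems are in section \ref{section:main}. All manifolds and structures are $C^\infty$.

\chapter{CR Manifolds and Parabolic Scaling}\label{chapter:geometry}

\section{The embedding problem}

A {\em CR structure} of codimension $c\ge 1$ on a manifold $M$ of dimension $2n+c$ is a subbundle $\VV\subseteq TM\otimes\CC$ of rank $n$ with
\[ \VV\cap\bar\VV=0,\qquad [\VV,\VV]\subseteq\VV . \]
Let $H\subseteq TM$ be the real part of $\VV\oplus\bar\VV$, and write $d=n+c$. Each real covector $\theta$ that annihilates $H_m$ defines a {\em Levi form} on $\bar\VV_m$,
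\[ \LL_\theta(L,L')=i\,\theta([L,\bar L']) . \]
We call $M$ {\em $2$-pseudoconcave} at $m$ if $\LL_\theta$ has at least two positive eigenvalues for every such $\theta\neq 0$. If $c=1$, we call $M$ {\em pseudoconvex} near $m$ if $\LL_\theta\ge 0$ for some nonvanishing local section $\theta$ of $H^\perp$.

A {\em CR function} is a function annihilated by $\VV$. The manifold is {\em locally embeddable} at $m$ if there are $d$ smooth CR functions near $m$ with linearly independent differentials. Such functions embed a neighborhood of $m$ in $\CC^d$, and the embedding induces $\VV$.

\vskip 6pt
\noindent{\bf Example.}
If $c=1$ and the Levi form is nondegenerate, then $H$ is a contact structure. Choose a metric in which the Levi eigenvalues are $\eta_j=\pm1$, and let $(p,q)$ be the signature. The model operator of $\Box_b$ on $(0,1)$-forms is diagonal. Up to a constant factor and the sign of $T$, its entries are the operators
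\[ \Delta+i\alpha_jT,\qquad \alpha_j=\sum_{l\ne j}\eta_l-\eta_j , \]
on the Heisenberg group, where $\Delta$ is the sublaplacian and $T$ spans the center (see [FS], [BG]). The Rockland condition excludes exactly the values $\alpha_j=\pm n,\pm(n+2),\ldots$. It therefore holds if and only if $p\ne1$ and $q\ne 1$.

\section{Formal complex structures}\label{section:formal}

A function or tensor is {\em flat} on $M$ if it vanishes there to infinite order. Consider an almost complex structure $J$ near $0\in\CC^d$, and a submanifold $M=\{\rho=0\}$ through $0$, where $\rho=(\rho_1,\ldots,\rho_c)$ is real and the forms $\db_J\rho_a$ are linearly independent. We say that $J$ is {\em formally integrable along $M$} if $T^{0,1}$ is closed under brackets modulo vector fields that are flat on $M$. The following lemma is standard.

\begin{lemma}\label{lemma:formal}
Every CR structure is locally of the form $\VV=T^{0,1}\cap(TM\otimes\CC)$ for an almost complex structure that is formally integrable along $M$.
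\end{lemma}
{\bf Proof.}
Choose a frame $V_1,\ldots,V_n$ of $\VV$, and commuting real vector fields $T_1,\ldots,T_c$ that span a complement of $H$. On $M\times\RR^c$, with coordinates $\rho_a$ on the second factor, consider
\[ N_a=\frac{\partial}{\partial\rho_a}+iT_a,\qquad V_j(\rho)=\exp\Big(-i\sum\rho_a\,{\rm ad}\,T_a\Big)V_j , \]
the latter as formal power series in $\rho$. Then $[N_a,N_b]=0$ and $[N_a,V_j(\rho)]=0$. The exponential preserves brackets and products with functions, so the span of the $V_j(\rho)$ is formally involutive. Realize these series by smooth vector fields, using Borel's lemma. Together with the $N_a$ they span the required bundle $T^{0,1}$.

\QED

For sections $Z,Z'$ of $T^{1,0}$ and a real function $u$, let
\[ \Hess\,u\,(Z,Z')=Z\bar Z'u-[Z,\bar Z']^{0,1}u . \]
This is a Hermitian form on $T^{1,0}$. For a unit vector $\xi\in\RR^c$, let $\ell_\xi$ be the restriction of $-\sum\xi_a\Hess\,\rho_a$ to $\bar\VV_0$. The forms $\theta_a=-i\db_J\rho_a|_{TM}$ are real and are a basis of $H^\perp$, and
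\[ \ell_\xi=\LL_\theta,\qquad \theta=\sum\xi_a\theta_a . \]
For $c=1$, $\ell_\xi$ is the usual Levi form of the domain $\{\xi\rho>0\}$.

Let $\Sigma$ be the unit sphere of $\RR^c$. If $c=1$ we also allow $\Sigma$ to be one of the two points $\pm1$. We write
\[ y=|\rho|,\qquad \xi=\rho/|\rho|,\qquad W=\{y>0,\ \xi\in\Sigma\} . \]
Thus $W$ is the complement of $M$, or one side of $M$. Through the end of section \ref{section:extension}, and in section \ref{section:technical}, we assume that $J$ is formally integrable along $M$ and that
\begin{equation}\label{eq:P}
\ell_\xi\ \mbox{ has at least two positive eigenvalues for every }\xi\in\Sigma .
\end{equation}

Choose linear coordinates $z$ in which $J$ is standard at $0$. Near $0$ the bundle $T^{0,1}$ has a frame
\[ \bar L_l=\frac{\partial}{\partial\bar z_l}+\mu_l,\qquad \mu_l=\sum_a\mu_l^a\frac{\partial}{\partial z_a} . \]
Let $E^q$ be the bundle of $(0,q)$-forms with values in $(1,0)$-vectors, for the {\em standard} structure of $\CC^d$. Its sections form a differential graded Lie algebra, with differential $\db$ and bracket
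\[ [\,d\bar z^I\otimes u,\ d\bar z^{I'}\otimes v\,]=d\bar z^I\wedge d\bar z^{I'}\otimes[u,v] . \]
Put $\mu=\sum d\bar z_l\otimes\mu_l$. For a small section $\gamma$ of $E^1$ define
\[ R(\gamma)=\db(\mu+\gamma)+\tfrac12[\mu+\gamma,\mu+\gamma],\qquad D_\gamma=\db+[\mu+\gamma,\,\cdot\,] . \]
The components of $R(\gamma)$ are the commutators of the vector fields $\bar L_l+\gamma_l$. So the almost complex structure defined by $\mu+\gamma$ is integrable exactly when $R(\gamma)=0$, and our assumption says that $R(0)$ is flat on $M$. We have the usual identities
\begin{equation}\label{eq:identities}
R(\gamma+\nu)=R(\gamma)+D_\gamma\nu+\tfrac12[\nu,\nu],\quad D_\gamma R(\gamma)=0,\quad D_\gamma^2=[R(\gamma),\,\cdot\,] .
\end{equation}

\section{A parabolic metric}\label{section:metric}

Choose a smooth frame $Y_1,\ldots,Y_d$ of $T^{1,0}$ near $0$ with $Y_j\rho=0$ for $j\le n$, and $Y_{n+a}\rho_b=\delta_{ab}$. On $W$ we rescale it according to the Heisenberg order,
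\[ Z_j=y^{1/2}Y_j\quad(j\le n),\qquad Z_{n+a}=y\,Y_{n+a} . \]
We call a function {\em uniform} if it is bounded near $0$ in $W$, together with all its iterated derivatives along the fields $Z_j,\bar Z_j$. Smooth functions of $(z,y^{1/2},\xi)$ are uniform, because these fields preserve that class. A vector field is uniform if its coefficients in the frame $Z_j,\bar Z_j$ are. For example, $y\,\partial/\partial z_a$ is uniform.

\begin{lemma}\label{lemma:charts}
There is $r_1>0$ such that for all $p\in W$ near $0$ the affine map
\[ \kappa_p(\zeta)=p+2\,{\rm Re}\sum\zeta_jZ_j(p),\qquad |\zeta|<r_1, \]
is a chart in $W$. In these charts the coefficients of the frame, and of the dual frame, are bounded in every $C^m$ independently of $p$.
\end{lemma}
{\bf Proof.}
Write $y_0=y(p)$. The differential of $\kappa_p$ is $O(y_0^{1/2})$ and its inverse is $O(y_0^{-1})$. The differential of $\rho\circ\kappa_p$ at $0$ is $O(y_0)$. Hence $\rho\circ\kappa_p/y_0$ is bounded in every $C^m$, and $y/y_0$ lies in $[\frac12,2]$ if $r_1$ is small. Also $Y_j\circ\kappa_p-Y_j(p)$ is $O(y_0^{1/2})$ in every $C^m$. It follows that $\kappa_p^*Z_j$ is bounded in every $C^m$. It equals $\partial/\partial\zeta_j$ at $\zeta=0$, so the dual frame is bounded as well if $r_1$ is small.

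\QED

In particular, brackets of uniform vector fields are uniform.

Now define the {\em lens}. For small $r>0$ and $\ep>0$, let
\[ x=r^2-|z|^2,\qquad X=\{z\in W\;|\;x>0,\ y<\ep x^2\},\qquad \varphi=\log\frac{\ep x^2}{y} . \]
So $\varphi>0$ on $X$. Put $\varkappa=y^{1/2}/x$, which is at most $\ep^{1/2}$ on $X$. For a frame field $Z$ we have $Zx=y^{1/2}b$ and $Z\log y=b'$ with $b,b'$ uniform, and so
\[ Z\log x=b\varkappa,\qquad Z\varkappa=(\tfrac12b'-b\varkappa)\varkappa . \]
Therefore all frame derivatives of $\log x$ of positive order are $O(\ep^{1/2})$ on $X$. In particular, all frame derivatives of $\varphi$ of positive order are bounded on $X$, independently of $\ep$.

The Hermitian matrix that matters for us is
\[ Q_{ij}=\Hess\,\varphi\,(Z_i,Z_j)-\tfrac12\,(Z_i\varphi)(\bar Z_j\varphi) . \]
We have
\[ \Hess(-\log y)=-\frac1y\sum\xi_a\,\Hess\,\rho_a+\frac1{y^2}\sum(2\xi_a\xi_b-\delta_{ab})\,\partial_J\rho_a\otimes\db_J\rho_b . \]
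Also $Z_j\log y=0$ for $j\le n$, and $Z_{n+a}\log y=\xi_a$. So on $X$,
\[ Q=Q_\xi+O(r+\ep^{1/2}),\qquad Q_\xi=\ell_\xi\oplus\big(\tfrac32\,\xi\xi^t-I\big) . \]
The second block has the eigenvalue $\frac12$ on $\xi$. By (\ref{eq:P}) and the compactness of $\Sigma$, there is $c_0>0$ such that every $Q_\xi$ has at least {\em three} eigenvalues $\ge c_0$.

We multiply the frame $(Z_j)$ by the matrix $\exp(KQ_\xi)$, for a large constant $K$. This matrix and its inverse are uniform, so the uniform functions and vector fields do not change, and the new frame satisfies the same bounds in the charts $\kappa_p$. Each eigenvalue $\kappa$ of $Q_\xi$ is replaced by $\kappa e^{2K\kappa}$. Any $d-2$ of the new eigenvalues include one of the three large ones, so their sum is at least $c_0e^{2Kc_0}-d/(2eK)$. Fix $K$ so that this is at least $3$, and then fix $r$ small. From now on $Z_j$ denotes the new frame. For all small $\ep$,
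\begin{equation}\label{eq:eigen}
\mbox{the sum of any $d-2$ eigenvalues of $Q$ is at least $2$ on $X$.}
\end{equation}
We give $W$ the Riemannian metric for which the real and imaginary parts of the $Z_j$ are orthonormal. Distances and integrals refer to this metric. {\em All constants below are independent of $\ep$}, unless stated otherwise.

\vskip 6pt
It remains to scale the bundles $E^q$. Write $\bar Z_j=\sum a_{jl}\bar L_l$, and define forms $\omega^j$ in the span of the $d\bar z_l$ by $d\bar z_l=\sum a_{jl}\,\omega^j$. We declare the sections
\[ \omega^I\otimes y\,\frac{\partial}{\partial z_a},\qquad |I|=q , \]
to be an orthonormal frame of $E^q$, and identify sections with their components. Let $e_j$ denote exterior multiplication by $\omega^j$. It is a constant matrix, and $e_je_i^*+e_i^*e_j=\delta_{ij}$.

\begin{lemma}\label{lemma:operators}
The bracket is a bilinear differential operator of total order one with uniform coefficients. For $\gamma=\sum\gamma_j^a\,\omega^j\otimes y\,\partial/\partial z_a$ we have
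\[ D_\gamma=\sum_je_j\bar Z_j^\gamma+B_\gamma,\qquad \bar Z_j^\gamma=\bar Z_j+\sum_a\gamma_j^a\,y\frac{\partial}{\partial z_a} , \]
where the matrix $B_\gamma$ is an affine function of $\gamma$ and its first derivatives, with uniform coefficients.
\end{lemma}
{\bf Proof.}
Before the change of frame by $\exp(KQ_\xi)$, each $\omega^j$ is $y^{-1/2}\eta^j$ or $y^{-1}\eta^j$, where $(\eta^j)$ is a smooth frame of the span of the $d\bar z_l$. The coefficientwise derivative of $\eta^j$ along a uniform vector field is $y^{1/2}$ times a uniform combination of the $\eta^l$. It is therefore $y$ times a uniform combination of the $\omega^l$. So the derivative of $y\,\omega^I$ along a uniform vector field is a uniform combination of the $y\,\omega^{I'}$, and this survives the change of frame.

The claim about the bracket follows, because $y\,\partial/\partial z_a$ is uniform. For $v=\sum v^b\otimes\partial/\partial z_b$, with forms $v^b$, we have
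\[ D_0v=\sum_j\omega^j\wedge\bar Z_jv-\sum_{l,b}d\bar z_l\wedge v^b\otimes\frac{\partial\mu_l}{\partial z_b} , \]
where $\bar Z_j$ acts on Euclidean coefficients. This has the stated form. Finally $D_\gamma=D_0+[\gamma,\,\cdot\,]$.

\QED

\section{Sobolev theory}

For an open set $U\subseteq X$, let $\|v\|_{m,U}$ be the $L^2$ Sobolev norm and $|v|_{m,U}$ the $C^m$ norm, both formed with frame derivatives of order at most $m$. We write $\|v\|$ for the $L^2$ norm. The lens will be shrunk by means of the bounded function
\[ \psi=1-e^{-\varphi/2},\qquad X_s=\{\psi>s\},\qquad X_0=X . \]

The frame derivatives of $R(0)$ are $O(y^N)$ for every $N$. Moreover $e^\varphi\le1/y$ and $y\le\ep$ on $X$, and the volume density is $O(y^{-n-2c})$. Hence
\begin{equation}\label{eq:initial}
\|e^{a\varphi}R(0)\|_{m,X}\le C_{a,m}\,\ep\qquad\mbox{for all }a,m\ge0 .
\end{equation}

\begin{lemma}\label{lemma:sobolev}
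Let $0\le s<s'<1$ and $\eta=s'-s$. The following hold, with constants that depend only on the indices $a,j,m$.

(1) $\ |e^{a\varphi}v|_{j,X_{s'}}\le C\eta^{-C}\,\|e^{2a\varphi}v\|_{0,X_s}^{1/2}\,\|v\|_{2j+2d+2,X_s}^{1/2}$.

(2) If $|\gamma|_{1,X_s}\le1$, then $\|R(\gamma)\|_{m,X_{s'}}\le C\eta^{-C}(1+\|\gamma\|_{m+1,X_s})$.

(3) If $|e^{4\varphi}\gamma|_{3,X_s}\le\delta\le1$ and $\Lambda\ge C/\eta$, there is a smooth $\gamma'$ on $X_{s'}$ with
\[ |e^{4\varphi}\gamma'|_{3}\le C\delta,\qquad |e^{4\varphi}(\gamma-\gamma')|_{2}\le C\Lambda^{-1},\qquad |\gamma'|_m\le C_m\Lambda^m\ \mbox{ for all }m . \]
\end{lemma}
{\bf Proof.}
The gradient of $\psi$ is bounded. So $X_{s'}$ can be covered by chart balls of radius comparable to $\eta$ that lie in $X_s$ and have bounded overlap. On each of them $e^\varphi$ is comparable to a constant. Rescale such a ball to unit size. Then (1) follows from the Sobolev inequality and interpolation. Statement (2) follows from (\ref{eq:identities}), (\ref{eq:initial}) and Moser's inequality
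\[ \|uv\|_m\le C(|u|_0\|v\|_m+\|u\|_m|v|_0) . \]
For (3), mollify $e^{4\varphi}\gamma$ at scale $1/\Lambda$ in the charts of Lemma \ref{lemma:charts}, patch with a partition of unity whose derivatives are uniformly bounded, and divide by $e^{4\varphi}$.

\QED

\section{A Carleman estimate}

The next estimate is the only place where the Levi form enters the analysis. It is a version of the classical estimates of [AV] and [H\"o]. We give the proof because we need it without integrability, and with a constant that does not depend on the weight.

\begin{proposition}\label{prop:carleman}
There are constants $\delta_0,C_0>0$ with the following property. Let $U\subseteq X$ be open and let $\gamma$ be smooth with $|\gamma|_{2,U}\le\delta_0$. Let $\Psi=G(\varphi)$, where $G$ is smooth, $G'\ge0$ and $G''\ge-\frac12G'$. Then $A=e^\Psi D_\gamma e^{-\Psi}$ and its formal adjoint satisfy
\[ \|Av\|^2+\|A^*v\|^2\ge\int\big(G'(\varphi)-C_0\big)\,|v|^2 \]
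for all $v\in C_c^\infty(U,E^2)$.
\end{proposition}
{\bf Proof.}
In this proof we write $\bar Z_j$ for $\bar Z_j^\gamma$, and $Z_j$ for its conjugate. The Hessian is that of the structure $\mu+\gamma$. The matrix $Q$ changes by $O(|\gamma|_1)$, so for small $\delta_0$ the statement (\ref{eq:eigen}) holds with $1$ in place of $2$. The divergences of the frame fields, and the coefficients in
\[ [Z_i,\bar Z_j]=\sum_l(a_{ij}^lZ_l+b_{ij}^l\bar Z_l) , \]
are bounded in $C^1$.

Let $P_j=\bar Z_j-(\bar Z_j\Psi)$, so that $P_j^*=-Z_j-(Z_j\Psi)-{\rm div}\,Z_j$. Then $A=A_0+B_\gamma$ with $A_0=\sum e_jP_j$, and
\[ A_0^*A_0+A_0A_0^*=\sum_jP_jP_j^*+\sum_{i,j}e_i^*e_j\,[P_i^*,P_j] . \]
We compute
\begin{align*}
[P_i^*,P_j]&=-[Z_i,\bar Z_j]+(Z_i\bar Z_j\Psi)+(\bar Z_jZ_i\Psi)+O(1)\\
&=2\,\Hess\,\Psi\,(Z_i,Z_j)+\sum_l(a_{ij}^lP_l^*-b_{ij}^lP_l)+O(1) ,
\end{align*}
where $O(1)$ is a bounded function that does not involve $\Psi$. In the terms containing $P_l$ we integrate by parts. All first order terms are then bounded by $C\|v\|(\|v\|+\sum\|P_l^*v\|)$, and can be absorbed. This leaves
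\[ \|A_0v\|^2+\|A_0^*v\|^2\ge2\int\sum_{i,j}\Hess\,\Psi\,(Z_i,Z_j)\,\ang{e_jv,e_iv}-C\|v\|^2 . \]
Now
\[ \Hess\,\Psi\,(Z_i,Z_j)=G'Q_{ij}+(G''+\tfrac12G')(Z_i\varphi)(\bar Z_j\varphi) , \]
and the second term makes a nonnegative contribution. At a given point, diagonalize $Q$, with eigenvalues $\kappa_j$. Since $v$ has degree two,
\[ \sum Q_{ij}\ang{e_jv,e_iv}=\sum_{|I|=2}\Big(\sum_{j\notin I}\kappa_j\Big)|v_I|^2\ge|v|^2 . \]
Finally, $\|Av\|^2+\|A^*v\|^2\ge\frac12(\|A_0v\|^2+\|A_0^*v\|^2)-C\|v\|^2$, because $B_\gamma$ is bounded.

\QED

\chapter{An embedding theorem for CR manifolds}\label{chapter:embedding}

\section{The correction step}\label{section:step}

Our weights have two parts. One part stays fixed and forces all corrections to be flat on $M$. The other is a growing multiple of $\psi$.

Fix a smooth convex function $F_0$ on $\RR$ with $F_0(t)=0$ for $t\le0$ and $F_0'(t)=1$ for $t\ge1$. Let $K_0\ge\max(8,2C_0)$ be a large constant, to be specified in section \ref{section:technical}. For a sequence $t_0=0$, $t_{j+1}\ge t_j+1$, put
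\begin{equation}\label{eq:F}
F(t)=K_0t+\sum_{j\ge1}F_0(t-t_j) .
\end{equation}
For $t\ge0$ we have $K_0\le F'(t)\le K_0+t$ and $F''\ge0$, and the derivatives of order at least two are bounded. These bounds do not depend on the sequence $(t_j)$. Moreover $F(t)/t\to\infty$.

For an integer $k\ge2$ let
\[ \tau_k=k^{3/2},\qquad \lambda_k=\tau_{k+1}-\tau_k\in[k^{1/2},2k^{1/2}],\qquad \sigma_k=k^{-5/4} . \]
The following proposition is the analytic core of the paper. Its proof is given in section \ref{section:technical}.

\begin{proposition}\label{prop:step}
There are constants $K_0,\delta,k_1,C$ and $C_m$, with $\delta\le 1$, independent of $\ep$ and of $(t_j)$, such that the following holds. Let $k\ge k_1$ and $0\le s\le\frac12$. Write $\lambda=\lambda_k$, and
\[ \Psi=\tau_k(\psi-s)+F(\varphi),\qquad U_i=X_{s+i\sigma_k/5}\quad(0\le i\le5) . \]
Let $\gamma$ be a smooth section of $E^1$ on $U_0$, put $R=R(\gamma)$, and assume
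\[ |e^{4\varphi}\gamma|_{3,U_0}\le\delta,\qquad |e^{4\varphi}R|_{1,U_1}\le e^{-\lambda},\qquad \|e^\Psi R\|_{1,U_0}\le a . \]
Then there is a smooth section $\nu$ of $E^1$ on $U_1$ such that
\begin{align}
&\|e^\Psi\nu\|_{0,U_1}\le a ,\label{eq:a}\\
&\|\nu\|_{m+1,U_2}\le C_m\big(\|R\|_{m,U_1}+e^{(m+2)\lambda}a\big)\quad\mbox{for all }m\ge0,\label{eq:b}\\
&\|e^{\Psi+\lambda(\psi-s)}R(\gamma+\nu)\|_{1,U_5}\le k^Ca\,\big(1+e^\lambda|e^{4\varphi}\nu|_{2,U_5}\big).\label{eq:c}
\end{align}
\end{proposition}
The bound in (\ref{eq:c}) is worse than the bound $a$ we started with. The gain is that it holds for a steeper weight.

\section{The extension theorem}\label{section:extension}

\begin{theorem}\label{thm:extension}
Let $J$ be formally integrable along $M$, and assume that $\ell_\xi$ has at least two positive eigenvalues for every $\xi\in\Sigma$. Then on a neighborhood of $0$ there is a smooth almost complex structure $J'$ that is integrable on $W$ and equals $J$ outside $W$. It agrees with $J$ to infinite order on $M$.
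\end{theorem}
{\bf Proof.}
The iteration starts at a large index $k_0\ge k_1$, which is chosen first. The thickness $\ep$ and the sequence $(t_j)$ are chosen afterwards. Put
\[ s_k=\sum_{j=k_0}^{k-1}\sigma_j,\qquad \Psi_k=\tau_k(\psi-s_k)+F(\varphi),\qquad a_k=\exp(-k^{9/8}) . \]
We take $k_0$ so large that $s_k<\frac12$ for all $k$, and $\sum_{j\ge k_0}j^{-2}\le\delta$. We construct smooth sections $\gamma_k$ on $X_{s_k}$, for $k\ge k_0$, that satisfy there
\begin{align}
&|e^{4\varphi}\gamma_k|_3\le\sum_{j=k_0}^{k-1}j^{-2},\label{eq:H1}\\
&\|e^{\Psi_k}R(\gamma_k)\|_1\le a_k,\label{eq:H2}\\
&1+\|\gamma_k\|_m\le k^{c_mk}\quad\mbox{for all }m\ge1.\label{eq:H3}
\end{align}
The constants $c_m$ are determined below. Neither they nor the other constants in the induction step depend on $k_0$, $\ep$ or $(t_j)$.

\vskip 6pt
{\em The induction step.}
Suppose that $\gamma_k$ is given, and let $U_i$ be as in Proposition \ref{prop:step}, with $s=s_k$. By Lemma \ref{lemma:sobolev}(2),
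\begin{equation}\label{eq:Rhigh}
\|R(\gamma_k)\|_{m,X_{s_k+\sigma_k/10}}\le k^{C_m}(1+\|\gamma_k\|_{m+1}) .
\end{equation}
Since $\Psi_k\ge8\varphi$ on $U_0$, we have $\|e^{8\varphi}R(\gamma_k)\|\le a_k$. Lemma \ref{lemma:sobolev}(1) and (\ref{eq:H3}) now give
\[ |e^{4\varphi}R(\gamma_k)|_{1,U_1}\le a_k^{1/2}k^{Ck}\le e^{-k}\le e^{-\lambda_k} \]
if $k_0$ is large, because $k^{9/8}$ grows faster than $k\log k$. So Proposition \ref{prop:step} applies with $a=a_k$, and provides a section $\nu_k$. We set
\[ \gamma_{k+1}=\gamma_k+\nu_k\quad\mbox{on }U_5=X_{s_{k+1}} . \]

For each $m$ the sequence $e^{(m+2)\lambda_k}a_k$ is bounded. Hence (\ref{eq:b}) and (\ref{eq:Rhigh}) give
\begin{equation}\label{eq:nuhigh}
1+\|\gamma_k\|_{m,U_0}+\|\nu_k\|_{m,U_2}\le k^{c_m}(1+\|\gamma_k\|_{m,U_0})
\end{equation}
for constants $c_m$ that depend only on those of Lemma \ref{lemma:sobolev} and Proposition \ref{prop:step}. This defines $c_m$, and proves (\ref{eq:H3}) for $k+1$.

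Next we interpolate between (\ref{eq:a}) and (\ref{eq:nuhigh}), and find for large $k_0$
\[ |e^{4\varphi}\nu_k|_{3,U_3}\le a_k^{1/2}k^{Ck}\le e^{-k} . \]
This proves (\ref{eq:H1}) for $k+1$. It also shows that the right hand side of (\ref{eq:c}) is at most $2k^Ca_k$. We have
\[ \Psi_{k+1}=\Psi_k+\lambda_k(\psi-s_k)-\tau_{k+1}\sigma_k,\qquad \tau_{k+1}\sigma_k\ge k^{1/4} . \]
Therefore
\[ \|e^{\Psi_{k+1}}R(\gamma_{k+1})\|_{1,U_5}\le2k^C\exp(-k^{1/4})\,a_k\le a_{k+1} \]
for large $k_0$, since $a_{k+1}/a_k\ge\exp(-2k^{1/8})$. This proves (\ref{eq:H2}) for $k+1$. We now fix $k_0$.

\vskip 6pt
{\em The start.}
Let $\gamma_{k_0}=0$. Only (\ref{eq:H2}) needs to be checked. On the set $\{t_j<\varphi\le t_{j+1}\}$ we have $F(\varphi)\le(K_0+j)\varphi$ and $F'(\varphi)\le Ce^\varphi$. So
\[ \|e^{F(\varphi)}R(0)\|_{1,X}\le C\sum_{j\ge0}\big\|e^{(K_0+j+1)\varphi}\big(|R(0)|+|\nabla R(0)|\big)\big\|_{0,\{\varphi>t_j\}} . \]
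By (\ref{eq:initial}) the term with $j=0$ is $O(\ep)$, and each integrand is square integrable on $X$. Given $\ep$, we can thus choose $t_1,t_2,\ldots$ so that the $j$-th term is at most $2^{-j}\ep$. Then
\[ \|e^{\Psi_{k_0}}R(0)\|_{1,X}\le C(k_0)\,\ep , \]
and this is at most $a_{k_0}$ for small $\ep$. We fix such an $\ep$, and the corresponding $F$.

\vskip 6pt
{\em The limit.}
For every $b\ge0$ the function $e^{2b\varphi-F(\varphi)}$ is bounded on $X$. So (\ref{eq:a}), (\ref{eq:H3}), (\ref{eq:nuhigh}) and Lemma \ref{lemma:sobolev}(1) give
\[ |e^{b\varphi}\nu_k|_{j,X_{1/2}}\le C_{b,j}\,a_k^{1/2}\,k^{C_{b,j}k} \]
for all $b$ and $j$. The right hand side is summable in $k$. Hence $\gamma=\sum\nu_k$ is smooth on $X_{1/2}$, and each of its frame derivatives is $O(e^{-b\varphi})$ for every $b$. By (\ref{eq:H2}) we have $R(\gamma)=0$ there.

The set $X_{1/2}$ contains the intersection of $W$ with a neighborhood of $0$, and on this intersection $e^{-\varphi}$ is comparable to $y$. Passing from frame components and derivatives to Euclidean ones costs finitely many powers of $y^{-1}$. So all Euclidean derivatives of $\gamma$ are $O(y^N)$ for every $N$, and $\gamma$ extends by zero to a smooth section near $0$ that is flat on $M$. The structure $J'$ defined by $\mu+\gamma$ has the required properties.

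\QED

\section{The embedding theorem}\label{section:main}

We use two published results. The theorem of Newlander and Nirenberg [NN] states that a smooth integrable almost complex structure has local holomorphic coordinates. Catlin [Ca1] proved its analog at the boundary: if an integrable almost complex structure is smooth up to a boundary that is pseudoconvex near $m$, then there are holomorphic coordinates near $m$ that are smooth up to the boundary. The strictly pseudoconvex case, which suffices for contact manifolds, is also due to Hanges and Jacobowitz [HJ].

\begin{theorem}\label{MAIN}
A smooth CR manifold $M$ is locally embeddable at $m$ in each of the following cases.

(a) $M$ has arbitrary codimension, and is $2$-pseudoconcave at $m$.

(b) $M$ has codimension one and is pseudoconvex near $m$, and its Levi form at $m$ has rank at least two.

In particular, every strictly pseudoconvex CR manifold of dimension five is locally embeddable in $\CC^3$.
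\end{theorem}
{\bf Proof.}
Choose $J$ as in Lemma \ref{lemma:formal}, with $m=0$.

In case (a), apply Theorem \ref{thm:extension} with $\Sigma$ the whole sphere. The structure $J'$ is integrable off $M$, and by continuity on a full neighborhood of $0$. By [NN] it has holomorphic coordinates.

In case (b), let $\Sigma$ be the point for which $W$ is the pseudoconvex side of $M$. Theorem \ref{thm:extension} gives an integrable structure $J'$ on $W\cup M$ that is smooth up to the boundary. By [Ca1] it has holomorphic coordinates that are smooth up to $M$.

In both cases $J'$ induces $\VV$ on $M$, so the coordinates restrict to CR functions. The restrictions have independent differentials, because $TM\otimes\CC$ and $T^{0,1}$ together span the complexified tangent space.

\QED

\begin{corollary}\label{cor:rockland}
Let $p+q=n\ge1$. The following are equivalent.

(1) Every CR structure of codimension one on a manifold of dimension $2n+1$, with Levi form of signature $(p,q)$, is locally embeddable.

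(2) The model operator of $\Box_b$ on $(0,1)$-forms for this signature is a Rockland operator.

(3) $p\ne1$ and $q\ne1$.
\end{corollary}
{\bf Proof.}
We saw in Chapter \ref{chapter:geometry} that (2) and (3) are equivalent. If (3) holds, then either $p,q\ge2$, or the Levi form is definite and $n\ge2$. So Theorem \ref{MAIN} gives (1). If (3) fails, there are smooth structures of signature $(p,q)$ that are not locally embeddable, by [Ni] and [JT].

\QED

\noindent{\bf Remark.}
The number two in Theorem \ref{thm:extension} cannot be lowered. Otherwise the proof of case (a) would embed the counterexamples of signature $(1,q)$, $q\ge 1$.

\vskip 6pt
A {\em CR vector bundle} is a complex vector bundle on $M$ with a flat partial connection along $\VV$.

\begin{corollary}
If $M$ satisfies (a) or (b) at $m$, then every smooth CR vector bundle on $M$ has a frame of CR sections near $m$. This applies in particular to strictly pseudoconvex manifolds of dimension five.
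\end{corollary}
{\bf Proof.}
In a smooth trivialization, with fiber coordinate $w\in\CC^N$, the partial connection is $V_j+\Gamma_j$, where $(V_j)$ is a frame of $\VV$. By flatness, the fields $V_j-(\Gamma_jw)\cdot\partial/\partial w$ and $\partial/\partial\bar w_i$ define a CR structure on the total space. Its Levi forms are the pull-backs of those of $M$, so it satisfies (a) or (b) as well.

Theorem \ref{MAIN} therefore provides CR functions $h_1,\ldots,h_N$ on the total space for which the matrix $g=(\partial h_i/\partial w_l)|_{w=0}$ is invertible at $m$. Differentiating the CR equations in $w$ gives $V_jg=g\Gamma_j$. Hence $(V_j+\Gamma_j)g^{-1}=0$, and the columns of $g^{-1}$ are the required frame.

\QED

\begin{corollary}
Let $J$ be an integrable almost complex structure that is smooth up to the boundary of a manifold. If the Levi form of the boundary has at least two negative eigenvalues at $m$, then near $m$ it extends across the boundary as a complex structure.
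\end{corollary}
{\bf Proof.}
Any smooth extension of $J$ is formally integrable along the boundary. Apply Theorem \ref{thm:extension} with $W$ the exterior side, and then [NN].

\QED

\section{A technical result}\label{section:technical}

It remains to prove Proposition \ref{prop:step}. We drop the index $k$ from $\tau,\lambda,\sigma$. The constants denoted $C$ may change from line to line, and $k$ is assumed to be large.

\vskip 6pt
\noindent{\bf Proof of Proposition \ref{prop:step}.}

{\em The definition of $\nu$.}
To avoid a loss of derivatives, we linearize at a smoothed structure. Apply Lemma \ref{lemma:sobolev}(3) with $\Lambda=e^\lambda$ to obtain $\gamma'$ on $U_1$. We fix $\delta$ so small that $|\gamma'|_2\le\delta_0$. Let $R'=R(\gamma')$. By (\ref{eq:identities}) and the hypothesis on $R$,
\begin{equation}\label{eq:small}
|e^{4\varphi}(\gamma-\gamma')|_{2,U_1}+|e^{4\varphi}R'|_{1,U_1}\le Ce^{-\lambda} .
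\end{equation}
Put
\[ A=e^\Psi D_{\gamma'}e^{-\Psi},\qquad \Box=AA^*+A^*A,\qquad f=e^\Psi R . \]
We have $\Psi=G(\varphi)$ with
\[ G'=\tfrac12\tau e^{-\varphi/2}+F'\ge K_0,\qquad G''=-\tfrac14\tau e^{-\varphi/2}+F''\ge-\tfrac12G' . \]
Since $K_0\ge\max(8,2C_0)$, Proposition \ref{prop:carleman} gives
\begin{equation}\label{eq:coercive}
\|Av\|^2+\|A^*v\|^2\ge\tfrac12\int G'|v|^2\ge\|v\|^2,\qquad v\in C_c^\infty(U_1,E^2).
\end{equation}
Complete $C_c^\infty(U_1,E^2)$ in the norm defined by the left hand side. The Riesz representation theorem provides a section $v$ with
\[ \Box v=f\ \mbox{ on }U_1,\qquad \|v\|\le\|f\|\le a,\qquad \|A^*v\|\le a . \]
The principal symbol of $\Box$ is scalar and elliptic, by Lemma \ref{lemma:operators}, so $v$ is smooth in $U_1$. Define
\[ u=A^*v,\qquad \nu=-e^{-\Psi}u,\qquad \beta=A^*Av=f-Au . \]
Then (\ref{eq:a}) holds.

\vskip 6pt
{\em Interior regularity.}
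We use the local estimates of Lemma \ref{lemma:elliptic} below. The radii $h(p)$ in that lemma vary slowly. So $U_2$ can be covered by balls $B'$ for which the larger balls $B$ lie in $U_1$ and have bounded overlap. On each such ball the functions $e^\varphi$, $e^\Psi$ and $e^{\lambda\psi}$ are comparable to constants.

Square and sum part (3) of the lemma. We have $e^{-\Psi}\le e^{-\varphi}$, and $(1+\varphi)^{m+2}e^{-\varphi}$ is bounded, so the result is (\ref{eq:b}). Likewise part (1), multiplied by $e^{-\varphi(p)}$, gives
\begin{equation}\label{eq:rough}
\|e^{-\varphi}u\|_{2,U_2}+\|e^{-\varphi}Av\|_{2,U_2}+\|e^{-\varphi}\beta\|_{1,U_2}\le k^Ca .
\end{equation}

\vskip 6pt
{\em The error $\beta$ is almost harmonic.}
For a section $\alpha$ of $E^1$ or $E^2$, let $S_\alpha$ be the first order operator
\[ S_\alpha g=e^\Psi[\alpha,e^{-\Psi}g] . \]
The derivatives of $\Psi$ of positive order are $O(k^2(1+\varphi))$. By Lemma \ref{lemma:operators}, on any open subset of $X$,
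\begin{equation}\label{eq:S}
\|e^{2\varphi}S_\alpha g\|_j\le Ck^2\,|e^{4\varphi}\alpha|_{j+1}\,\|e^{-\varphi}g\|_{j+1},\qquad j=0,1 .
\end{equation}
For $j=0$ the same bound holds for the formal adjoint $S_\alpha^*$. The identities (\ref{eq:identities}) give $Af=S_{\gamma'-\gamma}f$ and $A^2=S_{R'}$. Therefore
\[ A\beta=S_{\gamma'-\gamma}f-S_{R'}u,\qquad A^*\beta=S_{R'}^*Av . \]
From (\ref{eq:small}), (\ref{eq:rough}) and (\ref{eq:S}) we obtain
\begin{equation}\label{eq:harmonic}
\|e^{2\varphi}A\beta\|_{0,U_2}+\|e^{2\varphi}A^*\beta\|_{0,U_2}\le k^Ce^{-\lambda}a .
\end{equation}

\vskip 6pt
{\em The error $\beta$ decays.}
For a Lipschitz function $w\ge0$ with compact support in $U_2$, apply (\ref{eq:coercive}) to $w\beta$. This gives
\begin{equation}\label{eq:agmon}
\tfrac12\int G'w^2|\beta|^2\le2\|wA\beta\|^2+2\|wA^*\beta\|^2+C_1\int|dw|^2|\beta|^2 ,
\end{equation}
where $C_1$ depends only on the principal symbol of $A$. We want to take
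\[ w=\chi\,e^\Theta,\qquad \Theta=\lambda(\psi-s)+\varphi , \]
where $\chi$ is a function of $\psi$ with $0\le\chi\le1$ and $|d\chi|\le C/\sigma$, which vanishes outside $U_3$ and equals $1$ on $U_4$. We have
\[ |d\Theta|^2\le C_2(\lambda^2e^{-\varphi}+1),\qquad G'\ge\tfrac12\tau e^{-\varphi/2}+K_0 , \]
with $C_2$ depending only on the bound for $|d\varphi|$. We now specify $K_0\ge8C_1C_2$. Since $\lambda^2\le4k$ and $\tau=k^{3/2}$, we get for large $k$
\[ 2C_1|d\Theta|^2\le\tfrac14G' . \]
So the term with $d\Theta$ can be absorbed in the left hand side of (\ref{eq:agmon}).

This $w$ does not have compact support, and we justify its use as follows. In $\Theta$, replace the summand $\varphi$ by $\min(\varphi,2N-\varphi)$. The bound for $|d\Theta|$ is unchanged, and now $e^\Theta\beta\in L^2(U_2)$ by (\ref{eq:rough}). Multiply $w$ by a cutoff function of $(\log y)/N'$. The product has compact support in $U_2$, because $x\ge(y/\ep)^{1/2}$ on $X$. The gradient of this cutoff is $O(1/N')$. We absorb the term with $d\Theta$, let $N'\to\infty$, and then let $N\to\infty$. The result is
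\[ \|e^\Theta\beta\|_{0,U_4}\le C\big(\|e^\Theta A\beta\|_{0,U_2}+\|e^\Theta A^*\beta\|_{0,U_2}+\|\,|d\chi|\,e^\Theta\beta\|_{0,U_2}\big) . \]
We have $e^\Theta\le e^\lambda e^\varphi$, so the first two terms are bounded by (\ref{eq:harmonic}). On the support of $d\chi$ we have $\psi\le s+\sigma\le\frac34$ and $\lambda(\psi-s)\le\lambda\sigma\le1$. So $\varphi$ and $\Theta$ are bounded there, and (\ref{eq:rough}) bounds the third term. We conclude that
\[ \|e^{\lambda(\psi-s)+\varphi}\beta\|_{0,U_4}\le k^Ca . \]
Now multiply Lemma \ref{lemma:elliptic}(2) by $e^{\lambda(\psi(p)-s)}$, and sum over a cover of $U_5$ whose larger balls lie in $U_4$. Using $h^{-1}\le k^2e^{\varphi(p)}$ and (\ref{eq:harmonic}) we find
\begin{equation}\label{eq:decay}
\|e^{\lambda(\psi-s)}\beta\|_{1,U_5}\le k^Ca .
\end{equation}

\vskip 6pt
{\em The new obstruction.}
By (\ref{eq:identities}) we have
\[ R(\gamma+\nu)=R+D_{\gamma'}\nu+[\gamma-\gamma'+\tfrac12\nu,\,\nu] , \]
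that is,
\[ e^\Psi R(\gamma+\nu)=\beta-S_{\gamma-\gamma'}u-\tfrac12S_\nu u . \]
Multiply by $e^{\lambda(\psi-s)}$, whose $C^1$ norm is at most $C\lambda e^\lambda$. The first term is bounded by (\ref{eq:decay}). The other two are bounded by (\ref{eq:S}) with $j=1$, together with (\ref{eq:small}) and (\ref{eq:rough}). This gives (\ref{eq:c}).

\QED

We finish with the local estimates used above. They are the usual interior estimates, applied at a scale on which the weight is nearly constant.

\begin{lemma}\label{lemma:elliptic}
Let $A,\Box,v,f$ be as in the preceding proof. For $p\in U_2$ let
\[ h=h(p)=\frac1{\Lambda\,(1+\varphi(p))} , \]
and let $B'\subset B$ be the balls of radii $h/2$ and $h$ in the chart $\kappa_p$.

(1) If $\Lambda=k^2$, then
\[ \|A^*v\|_{2,B'}+\|Av\|_{2,B'}+\|A^*Av\|_{1,B'}\le Ch^{-3}(\|f\|_{1,B}+\|v\|_{0,B}) . \]

(2) If $\Lambda=k^2$, then every smooth section $\beta$ of $E^2$ satisfies
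\[ \|\beta\|_{1,B'}\le C(\|A\beta\|_{0,B}+\|A^*\beta\|_{0,B}+h^{-1}\|\beta\|_{0,B}) . \]

(3) If $\Lambda=e^\lambda$, then for all $m\ge0$
\[ \|e^{-\Psi}A^*v\|_{m+1,B'}\le C_m\big(\|e^{-\Psi}f\|_{m,B}+h^{-m-2}e^{-\Psi(p)}(\|f\|_{0,B}+\|v\|_{0,B})\big) . \]
\end{lemma}
{\bf Proof.}
In both cases $\Lambda\ge k^2$, so $h$ is much smaller than $\sigma$ and $B\subseteq U_1$. Dilate $B$ to the unit ball. The derivatives of $\Psi$ of positive order are $O(1/h)$, so after dilation $\Psi-\Psi(p)$ is bounded in every $C^m$. The coefficients of $hA$ and $hA^*$ are built from uniform functions, $\gamma'$, $h\nabla\gamma'$ and $h\nabla\Psi$. They are bounded in $C^2$, because $|\gamma'|_3\le C$. If $\Lambda=e^\lambda$ they are bounded in every $C^m$, because $|\gamma'|_m\le C_m\Lambda^m$.

The operator $h^2\Box$ is uniformly elliptic, and the system $(hA,hA^*)$ has uniformly injective symbol. Statements (1) and (2) are their interior estimates, from $H^1$ to $H^3$ and from $L^2$ to $H^1$, written in the original scale.

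For (3), apply the interior estimate from $H^m$ to $H^{m+2}$ to $e^{-\Psi(p)}v$, and then apply $e^{\Psi(p)-\Psi}A^*$. On the unit ball, the $H^m$ norm of $e^{-\Psi(p)}f$ is bounded by that of $e^{-\Psi}f$. By interpolation, the latter is bounded by the $L^2$ norms of $e^{-\Psi}f$ and of its derivatives of order exactly $m$. Returning to the original scale, we get
\[ \|e^{-\Psi}A^*v\|_{m+1,B'}\le C_m\big(\|e^{-\Psi}f\|_{m,B}+h^{-m}\|e^{-\Psi}f\|_{0,B}+h^{-m-2}e^{-\Psi(p)}\|v\|_{0,B}\big) , \]
which implies (3).

\QED

\chapter*{References}
\addcontentsline{toc}{chapter}{References}

\def\refitem{\par\vskip3pt\noindent\hangindent1em}

\refitem [Ag] S.\ Agmon, {\sl Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Math.\ Notes 29, Princeton University Press, 1982.

\refitem [Ak] T.\ Akahori, {\sl A new approach to the local embedding theorem of CR-structures for $n\ge4$}, Mem.\ Amer.\ Math.\ Soc.\ 67 (1987), no.\ 366.

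\refitem [AV] A.\ Andreotti and E.\ Vesentini, {\sl Carleman estimates for the Laplace--Beltrami equation on complex manifolds}, Publ.\ Math.\ IH\'ES 25 (1965), 81--130.

\refitem [BE] P.\ Baum and E.\ van Erp, {\sl K-homology and index theory on contact manifolds}, Acta Math.\ 213 (2014), 1--48.

\refitem [BG] R.\ Beals and P.\ Greiner, {\sl Calculus on Heisenberg Manifolds}, Annals of Mathematics Studies 119, Princeton University Press, 1988.

\refitem [Bo] L.\ Boutet de Monvel, {\sl Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975, Exp.\ 9.

\refitem [Ca1] D.\ Catlin, {\sl A Newlander--Nirenberg theorem for manifolds with boundary}, Michigan Math.\ J.\ 35 (1988), 233--240.

\refitem [Ca2] D.\ Catlin, {\sl Sufficient conditions for the extension of CR structures}, J.\ Geom.\ Anal.\ 4 (1994), 467--538.

\refitem [Er] E.\ van Erp, {\sl The Atiyah--Singer index formula for subelliptic operators on contact manifolds, Part I}, Ann.\ of Math.\ 171 (2010), 1647--1681.

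\refitem [FS] G.\ B.\ Folland and E.\ M.\ Stein, {\sl Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm.\ Pure Appl.\ Math.\ 27 (1974), 429--522.

\refitem [GE] A.\ Gorokhovsky and E.\ van Erp, {\sl The Heisenberg calculus, index theory and cyclic (co)homology}, arXiv:2010.02884.

\refitem [GK] M.\ Goffeng and A.\ Kuzmin, {\sl Index theory of hypoelliptic operators on Carnot manifolds}, arXiv:2203.04717.

\refitem [GW] X.\ Gong and S.\ M.\ Webster, {\sl Regularity in the local CR embedding problem}, J.\ Geom.\ Anal.\ 22 (2012), 261--293.

\refitem [HJ] N.\ Hanges and H.\ Jacobowitz, {\sl A remark on almost complex structures with boundary}, Amer.\ J.\ Math.\ 111 (1989), 53--64.

\refitem [H\"o] L.\ H\"ormander, {\sl $L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math.\ 113 (1965), 89--152.

\refitem [JT] H.\ Jacobowitz and F.\ Tr\`eves, {\sl Aberrant CR structures}, Hokkaido Math.\ J.\ 12 (1983), 276--292.

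\refitem [Ku] M.\ Kuranishi, {\sl Strongly pseudoconvex CR structures over small balls I, II, III}, Ann.\ of Math.\ 115 (1982), 451--500; 116 (1982), 1--64 and 249--330.

\refitem [La] C.\ Laurent-Thi\'ebaut, {\sl Stability of embeddability under perturbation of the CR structure for compact CR manifolds}, Trans.\ Amer.\ Math.\ Soc.\ 367 (2015), 943--958.

\refitem [Mo] O.\ Mohsen, {\sl On the index of maximally hypoelliptic differential operators}, arXiv:2201.13049.

\refitem [Ni] L.\ Nirenberg, {\sl On a question of Hans Lewy}, Russian Math.\ Surveys 29 (1974), 251--262.

\refitem [NN] A.\ Newlander and L.\ Nirenberg, {\sl Complex analytic coordinates in almost complex manifolds}, Ann.\ of Math.\ 65 (1957), 391--404.

\refitem [NR] A.\ Nagel and J.-P.\ Rosay, {\sl Nonexistence of homotopy formula for $(0,1)$ forms on hypersurfaces in $\CC^3$}, Duke Math.\ J.\ 58 (1989), 823--827.

\refitem [We1] S.\ M.\ Webster, {\sl On the proof of Kuranishi's embedding theorem}, Ann.\ Inst.\ H.\ Poincar\'e Anal.\ Non Lin\'eaire 6 (1989), 183--207.

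\refitem [We2] S.\ M.\ Webster, {\sl The integrability problem for CR vector bundles}, Proc.\ Sympos.\ Pure Math.\ 52, Part 3, AMS, 1991, 355--368.

\end{document}
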